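# Tightness is decidable on closed hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that lists the tight contact structures on any closed hyperbolic 3-manifold, each isotopy class exactly once. On these manifolds it is therefore decidable whether a contact structure is tight, whether two tight structures are isotopic or contactomorphic, and whether a tight structure exists.

## 1. Introduction

Manifolds are oriented. Contact structures are positive and cooriented.

Benedetti and Petronio [BP] encode contact structures by foliated branched spines. They end with two problems: determine effectively which encodings give tight structures, and determine when two give the same tight structure. The underlying decision problems do not depend on the encoding. The best previous results that I know are these.

- Honda [H2] solved both problems for handlebodies.
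- For closed manifolds they are solved wherever a classification is known. Among hyperbolic manifolds this covers special families of Dehn surgeries, such as those of [CM, MN].
- Colin, Giroux and Honda [CGH] proved that a closed atoroidal manifold has finitely many tight structures. Their proof does not determine which candidates are tight or which are isotopic.
- The characterizations of tightness in [HKM, W] quantify over infinitely many open books. The contact Kirby calculus of [KSV] certifies that two structures are the same, but does not bound the number of moves.
- Dynnikov and Prasolov [DP] solved the related isotopy problem for Legendrian links in the standard $S^3$.

**Theorem A.** *There is an algorithm which, given a closed hyperbolic 3-manifold $M$, outputs a finite list of tight contact structures on $M$ containing each isotopy class of tight structures exactly once.*

**Corollary B.** *For closed hyperbolic 3-manifolds the following are decidable, uniformly in the manifold:*

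1. *whether a given contact structure is tight;*
2. *whether two tight structures are isotopic, and whether they are contactomorphic;*
3. *whether the manifold carries a tight structure.*

A contact structure is given by a rational polynomial 1-form on a smooth real algebraic model of $M$, or by data from which such a form can be computed, such as a surgery diagram or an open book. No practical running time is claimed. Toroidal and Seifert manifolds are not covered.

**Outline.** We present a contact structure by a Legendrian graph with handlebody complement, and bound how far this graph ever needs to be stabilized. A highly twisted graph either has many commuting destabilizations, or its twisting is concentrated along thick families of tori, as in [CGH]. In the second case hyperbolic geometry provides a simplification, which we call an *escape*. Two features of escapes drive the proof. They can be placed so deep in the thick families that they commute with any given bounded set of moves. Also, the number of preliminary stabilizations they need depends only on their topology.

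We use Giroux's convex surface theory freely: flexibility, Legendrian realization and the criterion for tight neighbourhoods [Gi, H1]. We also use the following.

- **(F1)** A tight ball with convex boundary has connected dividing set and is determined by its boundary [El]. Call a convex disc *standard* if its boundary is Legendrian and its dividing set is one arc. Gluing along standard discs preserves tightness [H2].
- **(F2)** Take a bypass attaching arc on a convex sphere with connected dividing set. From one side the attachment is *trivial*: the bypass exists in a collar and changes nothing. From the other side it disconnects the dividing set [H2].
- **(F3)** Isotopic systems of convex discs with the same Legendrian boundary are related by bypass attachments. Tight structures on a handlebody with given convex boundary can be classified algorithmically from the dividing sets on a disc system [H2].
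- **(F4)** A smooth isotopy between Legendrian knots is approximated by a Legendrian isotopy after stabilizing [FT, DG]. The proof is local and also applies to arcs with fixed ends.
- **(F5)** In $\mathbb R^2\times\mathbb R$ with the form $\cos\theta\,dx-\sin\theta\,dy$, no compactly supported isotopy takes a vertical line to a Legendrian line of larger twisting. This follows from the twisting bound on $T^3$ [Ka].

"Bounded" means bounded by a number computable from $M$, and $C$ denotes any such number. In Stage 2 below, bounds may also depend on the integer $n_0$.

## 2. The graph and its moves

Let $K\subset M$ be a simple closed geodesic, with exterior $X$.

**Lemma 1.** *Let $S\subset M$ be a nonempty disjoint union of tori transverse to $K$, each meeting $K$. Then $S\cap X$ is compressible in $X$.*

*Proof.* The fundamental group of a component $T$ has trivial or cyclic image $G$ in $\pi_1M$, so $T$ lifts to $\mathbb H^3/G$. The lift lies in a metric ball, or in a tube about the core geodesic; call this region $V$.

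The preimage of $K$ meets $V$ in geodesic arcs and possibly the core. The distance from the centre or core is convex, so after a perturbation it has one critical point on each arc. The arcs are therefore simultaneously boundary-parallel. Each component $\ell$ of the preimage thus cobounds, with a curve in $\partial V$, a disc or annulus missing the other components.

Choose $\ell$ meeting $T$. An outermost intersection arc gives an arc in $T$ that joins two punctures and is parallel to a subarc of $\ell$. The loop around this arc is essential in $T\setminus K$ and null-homotopic in $M\setminus K$. Apply the loop theorem. ∎

The interior of $X$ is hyperbolic [Sa], so it decomposes into convex ideal polyhedra [EP]. Foliate the cusp torus by Euclidean meridians, and move the vertices of the induced tiling slightly so that they lie on distinct meridians. Each edge of the tiling is then a meridian or is transverse to the meridians.

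Extend the ideal edges radially to $K$. This gives a trivalent graph $L\supset K$. Its edges outside $K$ are the *legs*, and its vertices are the *feet*. The exterior $H$ of $L$ is a handlebody. The *faces* of the polyhedra cut it into balls, the *cells*.

A **state** is a deformation class of contact structures on $M$ for which $L$ is Legendrian. We usually fix the contact structure and move $L$ by ambient isotopies, which carry all topological data along. We write $L$ for the state.

Fix a plane field along $L$, tangent to $L$ and orientable along $K$. For an edge $e$, let $n_e\in\frac12\mathbb Z$ be minus the twisting of the contact planes relative to it. Choose the plane field so that $n_e\ge0$ forces at least ten negative turns along $e$ relative to every face. Put
$$n=\sum_{e\subset K}n_e,\qquad t=\sum_{e\text{ a leg}}n_e .$$
We consider only states with all $n_e\geq0$ and $n\ge1$. A **knot state** is defined in the same way using $K$ alone.

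For a Legendrian arc $a$ in the boundary of a surface, $\operatorname{tw}(a)$ is its twisting relative to that surface. There are two kinds of **descent**.

- A destabilization of an edge lowers its $n_e$ by $1$.
- A *corner move* uses a convex triangle with interior disjoint from $L$. Its sides are an end $a$ of a leg, an arc $b$ of an adjacent edge of $K$, and a Legendrian arc $a'$. Its dividing set is one arc from $a$ to $b$. We replace $a$ by $a'$. This lowers $t$ by $\frac12$ and transfers $\frac12$ between the two edges of $K$ at the foot.

A *move* is a descent or its inverse. Moves preserving $n$ are *light*. An inverse corner move is available near any foot, in either direction: slide the foot across a dividing curve of a small convex surface containing it.

A state or knot state is *loose* if its complement is overtwisted. We add a vertex $\bot$ adjacent to every loose state and loose knot state. Paths may pass through $\bot$.

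**Lemma 2.** *(a) Knot states with isotopic contact structures are connected by moves. A knot state with overtwisted contact structure is connected to $\bot$.*

*(b) States with the same knot state are connected by light moves. Every knot state lifts to a state, every descent of knot states lifts to a descent, and every loose knot state has a loose lift.*

*Proof.* Part (a) is (F4), since $K$ can be isotoped off an overtwisted disc.

In (b), the two systems of legs are smoothly isotopic with their feet on $K$. During the isotopy the direction of each foot makes an integral number of half-turns about $K$ relative to the contact planes. An inverse corner move changes this integer by $\pm1$. These moves can be ordered so that all $n_e$ stay nonnegative, because points in cyclic order on a circle of length $n>0$ can be moved one half-step at a time. Once the integers vanish, the isotopy can be made Legendrian near the feet, and (F4) applies.

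For the lifts, choose sufficiently stabilized legs missing the given bypass or overtwisted disc. ∎

**Lemma 3.** *Let $E$ be a disc bounded by Legendrian arcs $a,a'$, where $E\cap L=a$ lies in an edge $e$. Suppose that $\operatorname{tw}(a)\le0$ and that the* gain *$g=\operatorname{tw}(a')-\operatorname{tw}(a)$ is positive. Replacing $a$ by $a'$ lowers $n_e$ by $g$. If the result is a state, it is joined to $L$ by a path that changes only $e$ and never raises $n_e$ above its initial value. The same holds for knot states.*

*Proof.* Stabilize $a'$ until $\operatorname{tw}(a')\le 0$, which takes at most $g$ steps, and make $E$ convex. If there is a closed dividing curve, both states are loose.

Otherwise, destabilize $a$ and $a'$ along boundary-parallel dividing arcs, as in [EH], until all dividing arcs run from $a$ to $a'$. The two arcs are then Legendrian isotopic, so the states have a common destabilization. If it violates our lower bounds, alternate stabilizations and destabilizations instead; this is possible because stabilizations commute. ∎

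**Lemma 4.** *There is a universal constant $c$ with the following property. Suppose that $L$ crosses the interior of a convex surface in $\nu$ points. Consider the bypass or overtwisted disc given by an outermost dividing arc or an innermost contractible dividing curve. The crossing edges can be moved off it by a path that raises their total twisting number $\sum n_e$ by at most $c\nu$.*

*Proof.* A generic crossing point lies on a leaf that crosses the dividing set. We may therefore choose the transverse contact vector field tangent to $L$ near each crossing.

Join each crossing in the disc to the outside by a Legendrian path on the surface meeting the dividing set at most once. Take these paths disjoint. Replace a short piece of the edge by two nearby translates of the path, joined at the far end inside a Darboux ball. The old and new arcs cobound a strip, and their twisting relative to it is universally bounded. Stabilize the new arc a bounded number of times and apply Lemma 3 in reverse. ∎

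## 3. Face systems

Let $U$ be a standard neighbourhood of $L$. Over each edge it is a tube with the form $\cos\theta\,dx-\sin\theta\,dy$. Put the boundaries of the faces in minimal position with the dividing set of $\partial U$, and make them vertical along the tubes. A **face system** is a system of convex discs with these boundaries. It is *tight* if all its cells are tight.

A **track** is a vertical arc on a tube between two consecutive face boundaries. It lies on the boundary sphere of a cell. Its *points* are its intersections with the dividing set $\Gamma$ of that sphere. A track along $e$ has $2n_e$ points, up to bounded error.

Every descent is a bypass attachment to $\partial U$ along an arc missing the face boundaries. For a destabilization the arc lies on a track. For a corner move it runs from a leg tube to an adjacent tube of $K$. Only a face boundary that enters the foot from a tube of $K$ and returns to the same tube could block it. Our choice of meridians excludes this.

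A **configuration** is a face system with at most one bypass removed, such that the remaining cells are tight. There are three types.

- **(C0)** Nothing is removed.
- **(C1)** One face is thickened by a bypass attachment.
- **(C2)** The bypass of a descent, disjoint from the faces, is removed from its cell. We also delete the track segments alongside its base.

Gluing the removed piece to a neighbouring cell gives an *adjacent* face system, which need not be tight.

Three consecutive points on a track form a *triple*. It is **trivial** if the bypass along it is trivial from inside the cell. It then destabilizes the edge, and it remains trivial in every adjacent tight face system. Two descents *commute* if they have disjoint bypasses with disjoint bases. They then have a common further descent.

We need three elementary facts.

**(T1)** Whether $p_1,p_2,p_3$ is trivial depends only on the side of the chord $p_1p_2$ on which $p_3$ lies. So if consecutive points $p_1,p_2,\dots$ contain no trivial triple, their cyclic order on $\Gamma$ is
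$$p_1,p_3,p_5,\dots,p_6,p_4,p_2 .$$
Call such a sequence a *spiral*.

**(T2)** Suppose consecutive points $p_1,\dots,p_k$, with $k\ge2$, lie in an arc of $\Gamma$ containing neither $p_0$ nor $p_{k+1}$. Then $p_0,\dots,p_{k+1}$ contains a trivial triple. Indeed, in a spiral $p_1,p_2$ would separate $p_0$ from $p_{k+1}$.

**(T3)** Call two disjoint attaching arcs *linked* if their six points alternate on $\Gamma$. A trivial bypass only permutes the three arcs into which its points cut $\Gamma$. It therefore does not change whether an unlinked attaching arc is trivial.

**Lemma 5.** *There is a bounded $\kappa$ such that the following hold whenever some track of a configuration has at least $\kappa$ trivial triples.*

*(a) Any two descents given by trivial triples, or by the removed bypass, are joined by a chain of such descents in which consecutive ones commute.*

*(b) If an adjacent face system is not tight, some trivial triple leads to a loose state.*

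*Proof.* We first show:

$(*)$ *If an arc $z$ meets $\Gamma$ in at most five points, then any track segment disjoint from $z$ with twelve trivial triples contains a trivial triple having two points in one component of $\Gamma\setminus z$.*

The components of $\Gamma\setminus z$ cut the disc $S^2\setminus z$ into regions whose dual graph is a tree with at most five edges. So between its first and last trivial triples the segment has two consecutive points in one component $J$. Extend these to a maximal run in $J$. Either the run contains the first or last trivial triple, or (T2) applies. This proves $(*)$.

Now consider two successive trivial triples on the given track. If they overlap, apply $(*)$ to their union to find a triple commuting with both. If not, write them as $p_0p_1p_2$ and $p_{k-1}p_kp_{k+1}$, where $p_1,\dots,p_k$ is a spiral and $k\ge4$. Then $p_3,\dots,p_k$ lie in one component of $\Gamma\setminus\{p_0,p_1,p_2\}$, so the triples are unlinked and commute.

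Any other trivial triple commutes with one on the given track. In the same cell this follows from $(*)$. In a different cell we need only disjoint bases. The removed bypass in (C2) commutes with all of them. This proves (a).

For (b), the removed piece is glued along an arc $z$ whose attachment disconnects $\Gamma$. Choose a trivial triple in another cell or unlinked with $z$. After that descent, attachment along $z$ still disconnects $\Gamma$, so the exterior is overtwisted. ∎

Call a configuration **tame** if every track has fewer than $\kappa$ trivial triples. Call a tight face system **reduced** if no trivial triple gives a descent. A trivial triple fails to give a descent only because of our lower bounds, and then its track has bounded length. Enlarging $\kappa$, we may assume that reduced face systems are tame.

## 4. Prisms and tori

This section adapts the fibred prisms of [CGH]. Fix a tame configuration.

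A *family* is a maximal set of consecutive parallel dividing arcs in a face, running from one tube to another or back to the same tube. In type (C1) we omit the arcs affected by the bypass. By (T2), an outermost dividing arc away from the ends of the tracks produces a trivial triple. Hence the number of families is bounded.

A *stack* is an annulus on a cell boundary with the following properties. It is made of rectangles lying alternately in families and in tubes. In it $\Gamma$ consists of two parallel spiralling arcs, and the tracks cross it without trivial triples. Its *weight* is its number of turns.

**Lemma 6.** *All but boundedly many track points lie in a bounded number of disjoint stacks, each with boundedly many rectangles. After an isotopy, each stack bounds in its cell a* prism *of the form*
$$\{(x,y,\theta):(x,y)\in P,\ \theta_-(x,y)\le\theta\le\theta_+(x,y)\},$$
*with contact form $\cos\theta\,dx-\sin\theta\,dy$, where $P$ is a disc with corners. The vertical Legendrian fibres of the prisms and tubes fit together across the families.*

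*Proof.* Cut the tracks into boundedly many spirals. For one spiral $(p_i)$, let $J_i\subset\Gamma$ be the arc from $p_i$ to $p_{i+2}$ containing no other point of that spiral. These arcs have disjoint interiors.

Suppose $J_i$ contains points $q_j,q_{j+2}$ of another spiral. The track between them leaves $J_i$ on one side and returns on the other. It must cross the closed curve formed by $J_i$ and the track from $p_i$ to $p_{i+2}$, so $q_{j+1}\in J_i$. By (T1), a $J_i$ containing two points of $(q_j)$ therefore contains its first two or its last two. Thus, with boundedly many exceptions, $J_i$ meets each other spiral at most once and has bounded length.

The arcs $J_i$ and $J_{i+1}$ start side by side. They remain so unless they reach the edge of a family or the end of a track, which excludes boundedly many more $i$. The remaining ranges of $i$ sweep out stacks. A turn that meets a stack far from its ends lies within it. So, discarding repetitions and boundedly many turns, we make the stacks disjoint.

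There are two double spirals on an annulus. They are mirror images, and mirroring exchanges trivial and nontrivial triples. By (F5), the side of a model prism has no trivial triple, so every stack agrees with that model. Use flexibility to rule the families by vertical Legendrian arcs. The core of a stack meets $\Gamma$ twice and bounds a standard disc. Now (F1) lets us insert the model prisms. ∎

Standard discs cut a prism into **layers**, one for each turn. When we say that a set misses a layer, we mean that it also misses the adjoining tube segments. A set is **$k$-small** if it misses all but $k$ layers.

By (F1), the contact structure on each piece cut out by standard discs can be replaced by any tight model with the same boundary, independently of the other pieces. This has three consequences, which we call *locality*.

- The bypass of a trivial triple can be chosen to miss all layers except boundedly many near the triple. An overtwisted cell contains an overtwisted disc outside the layers.
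- After a descent, the layers it misses remain layers of a face system for the new state.
- Suppose a face system has a second collection of layers. A set that is $k$-small for the first may be assumed to miss all but $C(k+1)$ layers of the second. To see this, discard the layers of the second collection near the track points involved, and choose the models piece by piece.

Now assign an integer $m_i\ge0$ to the $i$-th stack. The *matching equations* say that, for each family, the sums of the $m_i$ on its two sides agree. The vector $w$ of weights satisfies them up to bounded error.

Given an exact solution $m$, place $m_i$ horizontal discs in the $i$-th prism, join them in order across the families, and fill in meridian discs of the tubes. This gives a closed embedded surface $S(m)$ transverse to the Legendrian fibres. The contact planes induce a line field on it. Hence:

**Lemma 7.** *Every component of every $S(m)$ has Euler characteristic zero. If $m$ is even, all components are tori.* ∎

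## 5. Escapes

We run one argument in two graphs, whose vertices have *heights*.

- **Stage 1.** Fix a large $n$. The vertices are the states with this $n$, which have height $t$, together with $\bot$ and all knot states with smaller $n$, which have height $-\infty$. Edges are moves and edges to $\bot$. A destabilization of $K$ joins a state to the resulting knot state.
- **Stage 2.** Fix $n_0>2c+2$. The vertices are the states with $n\le n_0$, which have height $n+t$, and $\bot$, which has height $-\infty$.

An **escape** $x$ of a state $L$ is one of the following. It has a *result* $L^x$ and a *rim*.

- **(E1)** A sequence of discs on legs as in Lemma 3. The rim contains the arcs $a'$.
- **(E2)** (Stage 1.) A triangle positioned as for a corner move, with $\operatorname{tw}(a')=0$ and $\operatorname{tw}(a),\operatorname{tw}(b)<0$. The edge containing $b$ must have $n_e\ge1$ before and after. We replace $a$ by $a'$, and the rim contains $a'$.
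- **(E3)** (Stage 1.) A disc as in Lemma 3 for the knot $K$, based on one edge with $n_e\geq1$. Its interior may cross legs. The result is a knot state, and the rim contains $a'$.
- **(E4)** An overtwisted disc missing $K$. It may cross legs in Stage 1 only. The result is $\bot$, and the rim contains its boundary.

The last two types occur in Stage 2. Their rim is a thickened torus fibred by Legendrian intervals, which the legs cross along fibres. It surrounds a solid torus $V$ in which $L$ consists, topologically, of the core $K$ and radial leg ends. A *divide* on a surface made of fibres is a curve along which the surface is tangent to the contact planes. Divides are Legendrian.

- **(E5)** The leg ends lie on disjoint parallel vertical annuli in $V$ and the rim, and twist negatively relative to them. Within the rim, we replace a segment of each leg end by a divide going once around its annulus, thereby lowering $t$. Topologically this is a Dehn twist along the rim, which is isotopic to the identity by rotating $V$. We allow a sequence of such twists.
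- **(E6)** The rim contains closed divides, on vertical annuli missing the legs, over a meridian and over the reference longitude. The result is $\bot$.

The *support* of an escape is the union of its discs, or of $V$ and the rim. Its *crossing number* is the number of crossings with legs in (E3) and (E4), and is zero otherwise.

**Lemma 8.** *For every $\nu$ one can compute $B$ with the following property. If $x$ is an escape of $L$ with crossing number at most $\nu$, then $L$ is joined to $L^x$ by a path rising at most $B$ above the height of $L$. In Stage 1, $B$ is independent of $n$.*

*Proof.* Type (E1) is Lemma 3, and type (E4) is Lemma 4.

For (E2), make the triangle convex. If it has a closed dividing curve, both states are loose. If a dividing arc has both ends on $b$, an outermost one gives a destabilization of $K$ common to both states. Otherwise, remove the arcs with both ends on $a$ or both on $a'$ by destabilizations, and those ending on $b$ by corner moves. Both states then descend to the same state.

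For (E3), make the disc convex. If it has a closed dividing curve, then $L^x$ is loose and Lemma 4 joins $L$ to $\bot$. Otherwise $a$ has more dividing endpoints than $a'$, so there is a bypass along $a$. Clear it of legs by Lemma 4 and destabilize $K$. The rest of the path in Lemma 3 has height $-\infty$. (If $\operatorname{tw}(a')>0$, we stabilize $a'$ first. The discs constructed below retain positive gain after this, and we include that condition in the definition of (E3).)

For (E5), perform the same Dehn twist in a thin collar inside the standard neighbourhood of $K$. Realize the result by a Legendrian graph $L^+$ whose leg ends are more twisted than those of $L$. By Lemma 2(b), $L^+$ is reached by light moves within that neighbourhood. Since $n\le n_0$, there are finitely many such neighbourhoods with their leg ends. So the rise is bounded, and a bound is found by search.

In each annulus, the leg ends of $L^+$ and $L^x$ are isotopic with fixed endpoints. Replace their common segment in $L^x$ by a parallel Legendrian copy on a convex strip. They then cobound a disc, and Lemma 3 applies to each end in turn.

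For (E6), the meridional divide bounds an overtwisted disc meeting $L$ in one point of $K$. If $n\le n_0-c$, Lemma 4 joins $L$ to $\bot$ within Stage 2. Otherwise we first lower $n$, as follows.

The longitudinal divide and $K$ cobound an annulus with boundary twistings $0$ and $-n$. Make it convex. Either $L$ is loose or the annulus contains a bypass for $K$. A contact isotopy along $K$ slides the feet off the base of the bypass, creating boundedly many crossings with legs. Lemma 4 removes them. Boundedly many inverse corner moves ensure that the edge carrying the base has $n_e\ge1$. Now destabilize. The rim is unchanged, so we can repeat this $c$ times. ∎

Suppose an isotopy $\varphi$ is supported off the rim and $\varphi(L)$ is Legendrian. Then $\varphi$ carries the discs or annuli of $x$ to discs or annuli for $\varphi(L)$, **with the same crossing number**. If the twisting inequalities still hold, they define an escape of $\varphi(L)$ with result $\varphi(L^x)$. We then say that $x$ *survives* $\varphi$. The support of $\varphi$ may meet the interiors of the discs in any way.

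## 6. Escapes exist

**Proposition 9.** *There is a bounded $\nu$ such that, for every $k$, one can compute $k'$ and $s$ with the following property. Take a tame configuration with $n\ge s$ in Stage 1, or with height at least $s$ in Stage 2. Mark any $k$ layers. Then there is an escape $x$ such that:*

1. *its crossing number is at most $\nu$, its support is $k'$-small, and its total gain is at most $k'$;*
2. *its rim lies in unmarked layers and their adjoining tubes;*
3. *its result is at least $k$ lower than $L$;*
4. *it survives every sequence of descents and escapes, of total gain less than $k$, supported off the rim.*

It is essential that $\nu$ does not depend on $k$.

### Step 1: a surface with thick collars

Let $\mathcal A$ be the set of integer linear forms in the weights with coefficients at most $\rho$ in absolute value. Here $\rho$ is a bounded number, large enough that $\mathcal A$ includes the matching equations and the forms used below.

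By the pigeonhole principle there is a computably bounded $R$, exceeding the errors in §4, such that each $|f(w)|$ with $f\in\mathcal A$ is either at most $R$ or *huge*. "Huge" means larger than a prescribed computable function of $R$ and $k$.

Choose an even integer vector $m$ within $CR$ of $w$ on which all forms of the first kind vanish. Then $m$ solves the matching equations, and **every form in $\mathcal A$ is zero or huge at $m$**. Put $S=S(m)$, a union of tori. For $s$ large, $S$ meets $K$ in Stage 1. In Stage 2 it is nonempty and misses $K$.

The surface $S$ cuts the cells into *blocks*. A *product block* lies between two consecutive discs of one stack. There are boundedly many other blocks. A *gap* is a rectangle in a face between consecutive arcs of $S$ in a family. Call a product block *near* if it can be reached from a non-product block by crossing at most $r$ gaps. The bounded number $r$ is fixed in Step 3, independently of $\rho$.

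The position of a near block in its stack, counted from either end, is the value at $m$ of a form with coefficients at most $Cr$. So for large $\rho$, near blocks are at huge distance from each other and from the ends of their stacks. Call a disc of $S$ *good* if it bounds a non-product block or a near block. Every good disc has a huge number of parallel discs behind it.

Consider a path of bounded length in good discs. Pushing it through the parallel discs sweeps out a vertical strip. Beyond depth $CR$ we may take this strip to be a union of Legendrian fibres. Each layer contributes divides to it. The depth varies by at most $CR$ along a divide, because $m$ is within $CR$ of $w$. We can therefore choose divides at any sufficiently large, computably bounded depth, avoiding the marked layers.

### Step 2: discs give escapes

**Half-discs and triangles.** Suppose a disc of bounded complexity is bounded by a path in good discs and an arc of $L$. Suppose this arc lies in one edge, or turns once from a leg to $K$. Extend the disc along the vertical strip to a divide $a'$ at depth $j$. Then $\operatorname{tw}(a')=0$, while each side on $L$ has twisting at most $-j+CR$. For large $j$ this is an escape of type (E1), (E2) or (E3) satisfying conditions 1–4. The edges that lose twisting still cross a huge number of layers, so the result respects our lower bounds.

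**Compressing discs.** Suppose a curve $\gamma$ in good discs bounds a disc of bounded complexity with interior disjoint from $S\cup K$. Suppose $\gamma$ is joined by a bounded path in good discs to a point $p\in S\cap L$. We require $p\in K$ if the disc crosses legs.

Push $\gamma$ along the path until it passes through $p$. Let $A$ be the vertical annulus over $\gamma$, and cap it with the disc. Then $L$ runs along a fibre of $A$ and leaves the capped annulus on the side where $p$ lay.

Let $\omega$ be the winding number along $\gamma$ of the line field on $S$, relative to the tangent of $\gamma$. Choose its sign so that $\omega=1$ when $\gamma$ bounds a disc in $S$ on the side away from $p$. Changing the side of $p$ changes the sign of $\omega$.

If $\omega=0$, the divides of $A$ are closed and bound overtwisted discs. Pushing one off the fibre over $p$ gives (E4).

Otherwise a divide $a'$ starting on $L$ returns to $L$ after $|\omega|$ turns. Let $a$ be the segment of $L$ between its ends. The curve $a\cup a'$ bounds a disc in the capped annulus, which we push off the rest of the fibre.

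Replacing $a$ by $a'$ raises the twisting relative to $A$ by $|\omega|$. The isotopy across the disc changes the framing given by $A$ by one kink. So the gain is
$$g=|\omega|+\varepsilon,\qquad \varepsilon=\pm1,$$
and $\varepsilon$ changes sign if $L$ leaves on the other side. When $\omega=1$, the picture is that of a vertical line and a capped cylinder over a small circle in (F5). Thus $\varepsilon=-1$ in that case, and $g=2$ when $\omega=-1$. Hence **$g\ge1$ whenever $\omega\ne0,1$.**

Since $\operatorname{tw}(a)+\operatorname{tw}(a')=-|\omega|$, we have $\operatorname{tw}(a)<0$ and $\operatorname{tw}(a')=\varepsilon/2$. If $\varepsilon=1$ then $g\ge2$, so the gain stays positive after stabilizing $a'$ once.

If $p\in K$ this gives (E3). If $p$ is on a leg, repeat at $k$ different depths, deepest first, to obtain (E1). In both cases include the arcs $a$ in the rim. Condition 4 is then automatic.

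It remains to choose $p$ so that $\omega\ne1$. If $\gamma$ bounds a disc in $S$, take $p$ on that side. If $\gamma$ is essential in its torus, at least one side works.

### Step 3: finding the discs

Below, the discs lie in manifolds with boundary pattern taken from a finite computable list, independent of $k$. By normal surface theory [Mat], if such a disc exists then one of bounded complexity exists. This defines $\nu$. The outermost arc arguments follow Floyd and Oertel [FO].

**Case 1: every nonzero solution supported on the support of $m$ gives a surface meeting $K$.** This occurs only in Stage 1.

Let $\mathcal I\subset X\setminus S$ be the union of the product blocks and those pieces of leg tubes surrounded entirely by product blocks. It is an interval bundle. Its frontier consists of vertical annuli and rectangles of bounded total size.

We claim that, for some bounded $r_0$, a block on this frontier is either within distance $r_0$ in $\mathcal I$ of a block adjoining $K$, or its whole component lies within distance $r_0$. We use Plante's growth argument [Pl].

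Let $N_j$ be the set of blocks within distance $j$. Their positions are values of forms with coefficients at most $Cj$, so $|N_j|\le Cj^C$. If the claim fails, then $|N_j|\geq j$ for $j\le r_0$. Given $\eta>0$, for $r_0$ large some $j<r_0$ satisfies
$$|N_{j+1}\setminus N_j|+C\le\eta|N_j| .$$
Counting the blocks of $N_j$ in each stack then solves the matching equations up to relative error $C\eta$, using only stacks that miss $K$. For a computably small $\eta$, linear programming yields an exact nonzero solution on these stacks. This contradicts the hypothesis and proves the claim. Take $r=r_0+C$.

Delete from $\mathcal I$ the components not adjoining $K$. Let $\mathcal G$ be the rest of $X\setminus S$. It has bounded complexity, and its boundary on $S$ lies in good discs. Transfer to $\mathcal I$ any component of $\mathcal G$ that is a product $D^2\times I$ attached along a frontier annulus.

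By Lemma 1, $S\cap X$ has a compressing disc. Minimize its intersection with the frontier. No frontier annulus compresses into $\mathcal I$, since every component of $\mathcal I$ adjoins $K$. An innermost circle or outermost arc then gives one of two discs in $\mathcal G$.

- A *monogon*, whose boundary consists of an arc in $S$ and one vertical arc of the frontier. Extend it by a vertical band in $\mathcal I$, over a bounded path, until it reaches $K$. The result is a half-disc based on one edge of $K$.
- A compressing disc for $S\cap X$. On the side of its boundary required in Step 2, the adjoining piece of $S\cap\partial\mathcal G$ must have a further boundary component. Indeed, that side is either a disc containing punctures or a side of a nonseparating curve in a punctured torus. The further boundary meets $\partial X$ or the frontier, and in either case a bounded path in good discs reaches $K$.

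Step 2 applies to both.

**Case 2: some nonzero solution $u$, supported on the support of $m$, gives a surface missing $K$.** We may take $T=S(u)$ connected.

Suppose an arc of $S$ in a face has both ends on the same side of that face, along a leg. An outermost such arc gives a half-disc, and Step 2 applies. Assume there is no such arc.

The boundary of each disc of $T$ is then a closed walk without backtracking in the dual graph of an ideal polyhedron. Its exterior dihedral angles sum to at least $2\pi$, with equality only for the link of an ideal vertex [Ri]. Since $\chi(T)=0$, Gauss–Bonnet forces equality throughout. So $T$ is the cusp torus.

*Stage 2.* The same reasoning applies to all components of $S$. The innermost one bounds a solid torus $V$ as in §5 and has a thick fibred collar outside it. Consider the winding numbers of a meridian and of the reference longitude. If both vanish, we obtain (E6). If one of them is $\omega\neq0$, then following a divide over that curve gains $|\omega|$ on each leg end. Repeating this $k$ times at large depth gives (E5).

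*Stage 1.* Choose an edge $e$ of $K$ that meets $S$. There is a vertical rectangle $Q\subset H$ with bottom along $e$, sides along the two adjacent leg ends, and top on $T$.

Put $S'=S(m+ju)$, with $j$ very large. The top of $Q$ lifts to a path in $S'$ through the middles of the stacks of $T$, since its position shifts by an amount independent of $j$. So we may assume that the top of $Q$ lies in $S'$.

The bottom of $Q$ meets $S'$. An innermost circle or outermost arc of $Q\cap S'$ therefore gives a compressing disc, a half-disc or a triangle in $H$, with interior disjoint from $S'$.

Cut $H\setminus S'$ along all gaps. The non-product pieces have bounded complexity and are the same as for $S$. Minimize the intersection of our disc with the gaps. Either it lies in a non-product piece, or an outermost arc gives a monogon there. Sliding a monogon along its gap to an edge of $L$ turns it into a half-disc. Thus we have a bounded compressing disc, half-disc or triangle for $S$ in $H$.

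For a compressing disc, the required side reaches a point of $L$ as in Case 1, because the sides of the gaps end on $L$. Step 2 applies in each case. This proves Proposition 9. ∎

## 7. The induction

Take $\nu$ from Proposition 9 and $B$ from Lemma 8, and put $D=B+2$. A **short escape** is any escape produced by Proposition 9 from a reduced face system with $k=D$.

We label vertices as follows.

- In Stage 1, label the vertices of height $-\infty$ by their components in the subgraph that they span.
- In Stage 2, fix $s_0$. Label the vertices of height at most $s_0$ by their components in the subgraph of height at most $s_0+B$.

**Proposition 10.** *If $n$ in Stage 1, or $s_0$ in Stage 2, exceeds a computable bound, this labelling extends to a labelling $\Phi$ of all vertices that is constant along edges. Every vertex is connected to an initially labelled vertex.*

*Proof.* We induct on the height $h$. Assume that $\Phi$ is defined below $h$ and is constant along edges there. Assume also that $\Phi(L)=\Phi(L^x)$ for every short escape of a state below $h$. For the initial vertices of Stage 2 this holds by Lemma 8. That lemma also gives:

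**(S)** *If a state has height at most $h-D$, then it has the same label as the result of any of its escapes with crossing number at most $\nu$.*

Let $L$ have height $h$. Its *options* are its descents, its short escapes, and the edge to $\bot$ if it is loose. Each option has a lower result, and hence a label. It suffices to show that there is an option and that all options have the same label. We then give $L$ that label.

The *local options* of a configuration are:

- the descents given by its trivial triples;
- its removed descent, in type (C2);
- its short escapes, if it is a reduced face system;
- the edge to $\bot$, if an adjacent face system is not tight.

Every tight face system has a local option, by Proposition 9.

**Claim.** *All local options of a tame configuration, and of its adjacent tight face systems, have the same label.*

Call an option *final* if it is a short escape, an overtwisted disc in a cell, or a destabilization of $K$ in Stage 1. Every final option is an escape whose result is at least $D$ lower.

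Start with an option $o$ as in the Claim. If it is not final, perform it. Locality provides a face system for the new state. If this system is not tight, it has a final option. If it is tight, it has a local option; we stop if that option is final and perform it otherwise. Continue until we meet a final option or the height has dropped by $D$.

After at most $2D$ descents we reach a state $Y$, possibly $L$ itself, in one of two situations. By induction:

- (i) $Y$ has height at most $h-D$, and $\Phi(Y)$ is the label of $o$; or
- (ii) $Y$ has a final option $f$, and $\Phi(Y^f)$ is the label of $o$.

By locality, these descents and the support of $f$ miss all but a computably bounded number of the original layers. Their total gain is also computably bounded.

Given two options, mark the layers used for both. Take $k\ge D$ larger than these bounds, and let $x$ be the escape of $L$ given by Proposition 9. We show that each of the two options has label $\Phi(L^x)$.

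The escape $x$ survives to $Y$. The base of each descent misses the rim, so $x$ either keeps all of that base or removes all of it. Thus $Y^x$ is obtained from $L^x$ by the descents whose bases are kept, and
$$\Phi(Y^x)=\Phi(L^x).$$
In situation (i), (S) gives $\Phi(Y)=\Phi(Y^x)$, as required.

In situation (ii), $x$ survives to $Y^f$. Also $f$ gives an escape of $Y^x$, because $Y^x$ lies in the union of $Y$ and the rim, and the support of $f$ misses the rim. Here we omit the discs of $f$ whose bases have been removed. The two orders give the same result $Z$, namely the image of $Y^x$ under the isotopy defining $f$. Both $Y^f$ and $Y^x$ have height at most $h-D$, so (S) gives
$$\Phi(Y^f)=\Phi(Z)=\Phi(Y^x).$$

This argument also covers results of height $-\infty$. For a knot state we ignore the legs and use Lemma 3 in place of (S). If one of $f,x$ has result $\bot$, it persists after the other, so both labels are that of $\bot$. The Claim follows.

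For a configuration that is not tame, Lemma 5 shows that all its local options have the same label. It also shares a trivial triple with each adjacent tight face system. Hence every tight face system has a well-defined label, and this label is preserved on passing through any configuration.

Each short escape is local for a tight face system. Each descent with non-loose result is local for a configuration of type (C2): choose the faces in the complement of its bypass.

If $L$ is not loose, all its face systems are tight. By (F3) they are connected through configurations of type (C1), so all options have the same label.

If $L$ is loose, it has a non-tight face system, obtained by choosing faces that miss an overtwisted disc. Starting from any tight face system, follow a sequence of bypasses towards this one. At the first failure of tightness we pass through a configuration with $\bot$ as a local option. So every local option has the label of $\bot$. Descents with loose result have that label too.

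This completes the induction. Following options downward, and using Lemma 8, connects every vertex to an initially labelled one. ∎

## 8. The algorithm

*Proof of Theorem A.* Compute the hyperbolic structure on $M$ [Man] and a simple closed geodesic $K$. Find a decomposition of its complement into convex ideal polyhedra by search; the existence of the required shapes is a decidable real algebraic condition. This gives $L$.

Compute $n_0>2c+2$ so that Stage 1 of Proposition 10 holds for all $n>n_0$. Then compute $B$ and $s_0$ for Stage 2.

Take a knot state with $n>n_0$. By Lemma 2(b) and Stage 1, it is connected to a lower knot state or to $\bot$. Moreover, all its lower neighbours, including $\bot$ if it is loose, are connected to each other below level $n$.

We can therefore remove the highest vertices of a path of knot states, one at a time. Any path whose ends are $\bot$ or have $n\le n_0$ can thus be replaced by one with $n\le n_0$ throughout. By Lemma 2(b), the new path lifts to the graph of Stage 2.

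Let $\mathcal B$ be the part of that graph of height at most $s_0+B$. Lemma 2(a) and Stage 2 now give three statements.

- Every tight structure is represented by a state of height at most $s_0$.
- A state of height at most $s_0$ represents an overtwisted structure if and only if it is connected to $\bot$ in $\mathcal B$.
- Two such states representing tight structures give isotopic structures if and only if they are connected in $\mathcal B$.

Identify all loose states with $\bot$. Then $\mathcal B$ is finite and computable. Its vertices are tight structures on the handlebody $H$ with one of finitely many boundary dividing sets, and (F3) lists them.

To compute the edges, enumerate the dividing sets of the finitely many configurations of type (C2). Each describes a descent. Bypass surgery and edge rounding give dividing sets for its two ends, and (F3) identifies these ends or shows them to be loose.

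Output one state of height at most $s_0$ from each component of $\mathcal B$ that contains such a state and does not contain $\bot$. ∎

*Proof of Corollary B.* By Gray's theorem and polynomial approximation, two contact structures are isotopic exactly when their forms are joined by a piecewise linear path of contact forms with rational polynomial vertices. Each proposed path can be checked by Tarski's algorithm. So isotopy is semidecidable. Overtwistedness is semidecidable in the same way, by searching for an embedded overtwisted ball.

Given a contact structure, search simultaneously for an overtwisted ball and for an isotopy to a member of the list of Theorem A. Exactly one search succeeds. This decides tightness and identifies the isotopy class of a tight structure. The list itself decides existence.

Finally, the mapping class group of $M$ is its finite isometry group, by Mostow rigidity and [GMT]. Isometries between closed hyperbolic manifolds can be computed from their hyperbolic structures. Applying them to the lists decides contactomorphism. ∎
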